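# Non-uniqueness of Einstein metrics on negatively curved four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed hyperbolic 4-manifold carries a single Einstein metric up to scale. We prove that this uniqueness is lost under arbitrarily small pinching. For every $k$ and every $\varepsilon>0$ we construct a closed 4-manifold which has a metric of curvature in $[-1-\varepsilon,-1]$, and also $k$ Einstein metrics with the same Einstein constant and different volumes. It is a hyperbolic cone-manifold with smooth singular locus and cone angles close to $2\pi$. The first step produces conformal classes on the 3-sphere which bound arbitrarily many Poincaré–Einstein metrics on the 4-ball.

**Résumé.** Nous construisons des variétés fermées de dimension 4, à courbure négative arbitrairement pincée, qui portent un nombre arbitrairement grand de métriques d'Einstein de même constante et de volumes distincts. Ce sont des cônes-variétés hyperboliques dont les angles sont proches de $2\pi$.

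&nbsp;

Closed Einstein manifolds of negative curvature are locally rigid [Ko], so one looks for new ones by letting a singular metric move. In dimension 3, Hodgson and Kerckhoff [HK] parametrized nearby hyperbolic cone structures by their cone angles. Montcouquiol [Mo] found the infinitesimal form of this theorem in higher dimensions, where Einstein metrics replace hyperbolic ones. He proposed to reach smooth Einstein manifolds by changing the angles. Smooth examples have since been obtained by Dehn filling [An, Ba] and on Gromov–Thurston branched covers [GT, FP, HJ2].

Behind these constructions lies the hope that an Einstein metric is a canonical structure on a negatively curved manifold, as a hyperbolic metric is in dimension 3. The main evidence comes from dimension 4. There Besson, Courtois and Gallot [BCG] proved that a closed hyperbolic manifold has no other Einstein metric; see [LeB] for a recent account. Hamenstädt [Ha] conjectures existence and uniqueness on all Gromov–Thurston manifolds. As far as we know, no closed negatively curved manifold was known to carry two non-homothetic Einstein metrics.

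We show that uniqueness fails in dimension 4, and that no pinching condition restores it.

The failure comes from the Poincaré–Einstein problem. Hawking and Page [HP] found two solutions on $\mathbb R^2\times S^2$ with the same conformal infinity. That manifold is not aspherical, so it is of no use in negative curvature. We need two solutions on the ball, where uniqueness holds near the round conformal class [CGQ]. We obtain them from the competition between the two ways of contracting a circle in a flat torus, which is familiar from the AdS soliton [HM, An].

## 1. Presentation of the results

Einstein metrics are normalized by $\mathrm{ric}=-3g$. Such a metric is *strictly stable* if the operator $\nabla^*\nabla-2\mathring R$ has a positive lower bound on $L^2$ symmetric 2-tensors.

**Theorem (6.2).** *Let $k\ge2$ and $\varepsilon>0$. There is a closed connected smooth 4-manifold $N$ which carries:*

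1. *a Riemannian metric with sectional curvature in $[-1-\varepsilon,-1]$;*
2. *a hyperbolic cone metric whose singular locus is a closed embedded surface, with cone angles in $(2\pi-\varepsilon,2\pi+\varepsilon)$;*
3. *$k$ smooth, strictly stable Einstein metrics of pairwise distinct volumes, each with sectional curvature less than $\varepsilon$.*

By strict stability these metrics are isolated in the moduli space [Be, §12.H]. So infinitesimal rigidity holds at each of them, while global rigidity fails.

**Theorem (4.3).** *Let $k\ge 2$ and $\varepsilon>0$. There is a smooth conformal class on $S^3$ which is the conformal infinity of $k$ strictly stable Poincaré–Einstein metrics on the 4-ball. Their sectional curvature is less than $\varepsilon$, and their Weyl energies $\int|W|^2$ are pairwise distinct.*

Sections 2 and 3 set up the Bochner formula and a weighted $L^2$ perturbation lemma. Weighted norms of this kind were used by Hamenstädt and Jäckel [HJ1], following Tian.

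Section 4 proves Theorem 4.3. The boundary metric is a long torus neck closed by two solid tori. Either family of circles can be contracted along the entire neck, and both choices give a ball.

The rest of the article places these metrics inside one closed manifold. Section 5 approximates the conformal infinity by that of a hyperbolic space into which many thin wedges have been inserted. Wedge insertion is due to Gromov and Thurston [GT], and we treat one direction at a time, as Nash does in [Na]. Section 6 closes up this cone-manifold, using subgroup separability [BHW] and the cutting and doubling of Agol and Belolipetsky–Thomson [Ag, BT]. This passage from open to closed manifolds plays the role of Brooks's theorem [Br] in dimension 3.

## 2. Preliminaries

### 2.1 Cone-manifolds and model metrics

Let $h$ be a metric of constant curvature $\kappa$ on a surface, and put
$$g=\frac{du^2}{V}+V\,d\theta^2+u^2h,\qquad V=u^2+\kappa-\frac mu .\tag{2.1}$$
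Set $\nu=m/u^3$. The curvature operator is diagonal. Its entries are $-1+\nu$ on the $(u,\theta)$-plane and on the tangent plane of the surface, and $-1-\nu/2$ on the four mixed planes. Hence $g$ is Einstein, and the eigenvalues of $\mathring R$ are
$$-3,\qquad 1+2\nu,\qquad 1-\nu,\qquad 1+\nu/2 .\tag{2.2}$$
The metric extends smoothly over the largest zero $u_+$ of $V$ when $\theta$ has period $4\pi/V'(u_+)$.

A *hyperbolic cone-manifold* is hyperbolic outside an embedded surface. Near that surface it is given by (2.1) with $\kappa=-1$ and $m=0$, and the period of $\theta$ is the cone angle.

For a cone angle $2\pi+\delta$ with $|\delta|$ small, there is a value $m=O(\delta)$ for which (2.1) is smooth. This is the *smoothed tube* of Fine and Premoselli [FP]. After a shift of $u$ by $O(\delta)$ near the axis, it is $(1+O(\delta))$-bilipschitz to the cone metric. For $u\geq2$ the two metrics differ by $O(\delta u^{-3})$. The curvature of the smoothed tube is $-1+O(\delta u^{-3})$ everywhere. The last two estimates hold with all derivatives.

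### 2.2 The Einstein equation in the Bianchi gauge

Put $E(g)=\mathrm{ric}(g)+3g$ and $\beta_G=\delta_G+\frac12d\,\mathrm{tr}_G$. For a background metric $G$,
$$E(G+h)+\delta^*_{G+h}\beta_G(h)=E(G)+\tfrac12Ph+\mathcal R(h).\tag{2.3}$$
Here $P=\Delta_L+6$, and $\mathcal R$ is a quasilinear second order expression vanishing quadratically at $h=0$. When $G$ is Einstein, $P=\nabla^*\nabla-2\mathring R$.

Let $Q(h)=\langle Ph,h\rangle_{L^2}$. If the curvature is bounded, then $Q(h)=\|\nabla h\|^2+O(\|h\|^2)$. Koiso's Weitzenböck formula [Be, 12.69] gives
$$Q(h)=\|d^\nabla h\|^2+\|\delta h\|^2+\int\langle(3-\mathring R)h,h\rangle+O\Big(\int|E(G)||h|^2\Big).\tag{2.4}$$
For a bounded Lipschitz function $w$,
$$\langle Ph,w^2h\rangle=Q(wh)-\int|\nabla w|^2|h|^2 .\tag{2.5}$$

We write $H^\infty$ for the tensors whose covariant derivatives of all orders are in $L^2$. *Bounded geometry* means bounds on the curvature and its derivatives, and a lower bound on the injectivity radius. Uniformity in a parameter will only be needed for twenty derivatives.

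### 2.3 Fillings

Let $\mathbb B$ be the open 4-ball and $z$ a boundary defining function. Estimates $O(z^j)$ for smooth tensors include covariant derivatives. Note that an $O(z^3)$ tensor is in $H^\infty$.

A *filling* of a metric $\gamma$ on $S^3$ is an Einstein metric $G+h$ on $\mathbb B$ such that $G$ is smoothly conformally compact with conformal infinity $[\gamma]$, $E(G)=O(z^3)$, and $h\in H^\infty$. The regularity theory of [Lee, CDLS] shows that the fillings constructed below are conformally compact in the ordinary sense. The proofs do not use this.

In the geodesic collar associated with $\gamma$,
$$G=z^{-2}\big(dz^2+\gamma+z^2\gamma_2+O(z^3)\big),$$
where $\gamma_2$ is locally determined by $\gamma$ [FG]. This has two consequences.

- Near a point where $\gamma$ is flat, a filling is hyperbolic up to an element of $H^\infty$.
- Two fillings of $\gamma$ differ by an element of $H^\infty$ once their collars are identified. By Cerf's theorem this identification extends over the balls, and we always make it.

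## 3. $L^2$ analysis

Let $\mathcal W$ be a family of bounded positive Lipschitz functions with $|\nabla w|\le3w$. Put
$$\|f\|_{s,\mathcal W}^2=\sup_{w\in\mathcal W}\sum_{i\le s}\int w^2|\nabla^if|^2 .$$

**Lemma 3.1.** *Let $G$ be complete, with bounded curvature and curvature derivatives. Suppose that for some $c>0$:*

*(a) $Q(h)\ge\int(c+|\nabla w|^2/w^2)|h|^2$ for all $h$ and all $w\in\mathcal W$;*

*(b) $\sup|f|\le c^{-1}\|f\|_{3,\mathcal W}$ for all tensors $f$.*

*If $E(G)\in H^\infty$ and $\|E(G)\|_{10,\mathcal W}$ is small enough, there is $h\in H^\infty$ such that $G+h$ is Einstein and strictly stable, with*
$$\|h\|_{12,\mathcal W}\le C\|E(G)\|_{10,\mathcal W},\qquad\|h\|_{H^{12}}\le C\|E(G)\|_{H^{10}} .$$
*The constants depend only on $c$ and on the curvature bounds. If a compact group acts by isometries preserving each weight, (b) is needed only for invariant tensors.*

*Proof.* By (a), $P$ is invertible on $L^2$, and (2.5) gives $c\|wh\|\le\|wPh\|$. Integration by parts then gives $\|h\|_{12,\mathcal W}\le C\|Ph\|_{10,\mathcal W}$, and likewise without weights.

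The first ten derivatives of $\mathcal R(h)$ are bounded pointwise by $C\|h\|_{C^7}\sum_{i\le12}|\nabla^ih|$, and there is a similar bound for differences. By (b), the map
$$h\mapsto-2P^{-1}\big(E(G)+\mathcal R(h)\big)$$
is a contraction of a small ball for $\|\cdot\|_{12,\mathcal W}$. The iterates starting at $0$ satisfy the unweighted bound too, and they are invariant if a group acts. The fixed point is in $H^\infty$ by elliptic regularity.

Put $g=G+h$ and apply $\beta_g$ to (2.3). The form $\omega=\beta_G(h)$ satisfies $\nabla^*\nabla\omega=\mathrm{ric}(\omega)$. The Ricci curvature of $g$ is negative, so integration by parts gives $\omega=0$. Hence $E(g)=0$. Strict stability follows from (a), since $h$ is small in $C^3$. ∎

**Lemma 3.2.** *Let $\eta>0$, and let $h$ be supported where the curvature of $G$ is sufficiently close to $-1$. Then $Q(h)\ge(2-\eta)\|h\|^2$. Suppose also that there is a function $B$ for which $|\nabla B|-1$ and $\nabla^2B-G+dB^2$ are sufficiently small on that region. Then $Q(h)\ge(\frac94-\eta)\|h\|^2$.*

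*Proof.* The first claim is (2.4), since $3-\mathring R\ge2$ in curvature $-1$.

For the second we use the identity of Donnelly and Xavier [DX]. View $h$ as a 1-form with values in $T^*$, and set $T=\frac12|h|^2G-h\circ h$. Differentiation gives
$$(\operatorname{div}T)(\nabla B)=\langle d^\nabla h,dB\wedge h\rangle+\langle\delta h,h(\nabla B)\rangle .$$
This is at most $|\nabla B|\,|h|\,(|d^\nabla h|^2+|\delta h|^2)^{1/2}$ in absolute value. Up to a small multiple of $|h|^2$, we also have $\langle T,\nabla^2B\rangle\ge(\frac32-1)|h|^2$. Integrating, we get $\|d^\nabla h\|^2+\|\delta h\|^2\ge\frac14\|h\|^2$ up to a small error. Insert this in (2.4). ∎

We say that $(X_j,G_j)$ *converges* to $(X,g)$ if the $X_j$ contain the terms of a compact exhaustion of $X$, and $G_j\to g$ in $C^3$ on compact sets. The manifold $X$ may be disconnected.

**Lemma 3.3.** *Let $(X_j,G_j)$ converge to a complete, strictly stable $(X,g)$. Suppose that $Q_{G_j}(h)\ge\lambda\|h\|^2$ for $h$ supported outside a fixed compact set $K_0\subset X$. For $0\le\lambda'<\lambda$ there are a compact set $K\subset X$ and $c>0$ such that, for large $j$,*
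$$Q_{G_j}(h)\ge c\|h\|^2+\lambda'\int_{X_j\setminus K}|h|^2 .$$

*Proof.* Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ near $K_0$ and with $K=\operatorname{supp}\chi_1$ compact in $X$. By completeness the gradients can be made as small as we wish. We have
$$Q(h)=Q(\chi_1h)+Q(\chi_2h)-\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)|h|^2 .$$
Strict stability of $g$ bounds the first term from below, and the hypothesis bounds the second. ∎

Taking $\mathcal W=\{1\}$, we obtain the following.

**Corollary 3.4.** *Let complete manifolds $(X_j,G_j)$ of uniformly bounded geometry converge to a complete, strictly stable Einstein manifold. Suppose that their curvature is sufficiently close to $-1$ outside a fixed compact set, that $E(G_j)\in H^\infty$, and that $\|E(G_j)\|_{H^{10}}\to0$. Then for large $j$ there are strictly stable Einstein metrics $G_j+h_j$, with $h_j\in H^\infty$ and $\|h_j\|_{H^{12}}\to0$.*

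## 4. Einstein fillings of the three-sphere

### 4.1 The boundary metric

Fix a smooth nonincreasing function $p$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $L$ define $A(t)$ by
$$A(t)=t\ \ (0\le t\le L),\qquad A'(t)=p(s/L),\qquad s=\int_L^t\frac{dt}{A}.$$
This function reaches a constant value $A_\infty\ge L$ at a finite time $t_L$.

We put on $S^3$ the metric
$$\gamma=dt^2+a(t)^2d\theta^2+b(t)^2d\varphi^2,\qquad\theta,\varphi\in\mathbb R/2\pi\mathbb Z,$$
made of four consecutive pieces:

1. the solid torus $0\le t\le t_L$, with $(a,b)=(A(t),1)$;
2. a flat cylinder of length $\Lambda\geq1$, with $(a,b)=(A_\infty,1)$;
3. a cylinder along which $(a,b)$ passes from $(A_\infty,1)$ to $(1,A_\infty)$;
4. the first piece, reversed, with $\theta$ and $\varphi$ exchanged.

The third piece is chosen after $L$, and varies as slowly as we wish. In this section $o(1)$ refers to $L\to\infty$, uniformly in $\Lambda$.

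### 4.2 Two approximate solutions

We describe the metric which contracts the $\theta$-circles. The other one is obtained by exchanging $\theta$ and $\varphi$ in the argument.

Write
$$a^{-2}\gamma=d\theta^2+h,\qquad h=ds^2+\ell^2d\varphi^2,\qquad ds=dt/a,\quad\ell=b/a .$$
The metric $h$ lives on a plane, whose pole is at the end of the fourth piece. Let $\kappa$ be its curvature.

On the first piece, $\ell'/\ell=-p(s/L)$ and $\kappa=-p(s/L)^2+O(1/L)$. In particular $h$ is hyperbolic near infinity. On the fourth piece, $\ell$ is the function $A$ of the distance to the pole. There $h$ is flat on the disc of radius $L$, and $\kappa=O(1/L)$ beyond it.

These formulas, and the slowness of the third piece, give
$$-1-o(1)\le\kappa\le o(1),\qquad|\nabla^i\kappa|=o(1)\quad(1\le i\le30).\tag{4.1}$$
For any fixed $\ell_0$, outside the disc of radius $\ell_0$ about the pole, they also give
$$|\ell'/\ell|\le|\kappa|^{1/2}+\ell_0^{-1}+o(1).\tag{4.2}$$

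For constant $\kappa$, the metric (2.1) is smooth with $\theta$ of period $2\pi$ when
$$u_+=\tfrac13\big(1+\sqrt{1-3\kappa}\big),\qquad m=u_+^3+\kappa u_+ .$$
As $\kappa$ runs over $[-1,0]$, $u_+$ decreases from $1$ to $\frac23$, and $m=2u_+^2(1-u_+)\ge0$.

Parametrize the $(u,\theta)$-plane by $\xi\in\mathbb R^2$. We take $u$ to be a smooth function of $(\kappa,|\xi|^2)$, with positive derivative in $|\xi|^2$, equal to $u_+$ at $\xi=0$ and to $|\xi|$ for $|\xi|\ge2$. This gives a smooth family of metrics $\sigma_\kappa$ on $\mathbb R^2$. Define
$$G=\sigma_{\kappa}+u^2h\quad\text{on }\mathbb R^2\times\mathbb R^2,$$
where $\kappa$ is now the variable curvature of $h$.

At each point, the curvature of $G$ differs from that of (2.1) only by terms containing a derivative of $\kappa$. For large $u$, the function $\kappa$ enters through $V/u^2=1+O(u^{-2})$, and a derivative along the base costs a factor $u^{-1}$. Therefore
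$$|\nabla^iE(G)|\le o(1)\,u^{-3}\qquad(i\le10).\tag{4.3}$$
Moreover $E(G)$ vanishes wherever $\kappa$ is locally constant.

For $t>0$, the function $a/u$ gives a smooth compactification with boundary metric $\gamma$. Near $t=0$ the metric is hyperbolic: the substitution $t^2=r^2+z^2$, $u=t/z$ turns it into
$$z^{-2}(dz^2+dr^2+r^2d\theta^2+d\varphi^2).$$
So $G$ is smoothly conformally compact on $D^2\times D^2$, with its corner rounded. Its conformal infinity is $[\gamma]$, and $E(G)=O(z^3)$.

### 4.3 Positivity

**Lemma 4.1.** *There is $c>0$ such that, for large $L$, every symmetric tensor $f$ satisfies $Q_G(f)\ge\int(|\kappa|+c)|f|^2$.*

*Proof.* We have $\nu=(1+\kappa/u_+^2)(u_+/u)^3$. Put $\bar r=\min(|\xi|,1)$. By (2.2) and (4.1),
$$3-\mathring R\ \ge\ 2-2\nu-o(1)\ \ge\ \max\big(2|\kappa|,\,c_1\bar r^2\big)-o(1).$$
By (2.4), $Q(f)$ is at least the integral of the right-hand side against $|f|^2$.

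Let $Z$ be the vector field $\xi\cdot\partial_\xi$, cut off outside $|\xi|\le1$. Then $|Z|+|2-\operatorname{div}Z|\le C\bar r$. Integrating $\operatorname{div}(|f|^2Z)$ gives
$$\|f\|^2\le C\|\bar rf\|\,\big(\|f\|+\|\nabla f\|\big).$$
If $\|f\|=1$, then $\|\bar rf\|^2\le C(Q(f)+o(1))$ and $\|\nabla f\|^2\le Q(f)+C$. Hence $Q(f)\ge c_2>0$. Average this bound with $Q(f)\ge\int(2|\kappa|-o(1))|f|^2$. ∎

**Theorem 4.2.** *For every $\varepsilon>0$ there is a metric on $S^3$, flat on an open set, with two strictly stable fillings of sectional curvature less than $\varepsilon$ and of different Weyl energies.*

*Proof.* The $\varphi$-circles of $G$ can be extremely short or long, so we use weights which compensate for their length. Let $\tilde\ell=\ell_0$ on the disc of radius $\ell_0$ about the pole, and $\tilde\ell=\ell$ elsewhere. Take
$$\mathcal W=\big\{\tilde\ell^{-1/2}e^{-\vartheta|s-s_0|}\big\}_{s_0}.$$
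Since $|\nabla s|=1/u\le\frac32+o(1)$, inequality (4.2) gives
$$|\nabla w|/w\le\tfrac34|\kappa|^{1/2}+\tfrac34\ell_0^{-1}+\tfrac32\vartheta+o(1).$$
Fix $\ell_0$ large and $\vartheta>0$ small, in terms of the constant of Lemma 4.1. Then condition (a) of Lemma 3.1 holds.

We check (b) for tensors invariant under the torus. Over the disc of radius $\ell_0$ the geometry is uniformly bounded. Elsewhere, unwrap $\varphi$. The local cover has uniformly bounded geometry. The integral of an invariant function $|f|^2$ over one of its unit balls is at most $C\ell(s_0)^{-1}\int_{|s-s_0|\le2}|f|^2$. Sobolev's inequality gives (b).

The volume form is $u^2\ell\,du\,d\theta\,ds\,d\varphi$. So (4.3) gives $\|E(G)\|_{10,\mathcal W}=o(1)$. Fix $L$ large. For every $\Lambda$, Lemma 3.1 provides a strictly stable filling $G+f$. Its sectional curvature is less than $\varepsilon$, because $\nu\le1+o(1)$. The same argument applies to the $\varphi$-circles.

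Now let $\Lambda\to\infty$. Since $E(G)$ vanishes over the second piece, $\|f\|_{H^{12}}$ stays bounded. Over that piece, $\int|W(G)|^2$ is a fixed positive constant $C_0$ times the area of the base. This area is $2\pi\Lambda A_\infty^{-2}$ for the first filling and $2\pi\Lambda A_\infty$ for the second. The two energies are thus
$$2\pi C_0A_\infty^{-2}\Lambda+O(\Lambda^{1/2})\quad\text{and}\quad2\pi C_0A_\infty\Lambda+O(\Lambda^{1/2}).$$
They differ when $\Lambda$ is large. ∎

**Theorem 4.3.** *For every $k$ and $\varepsilon>0$, some smooth metric on $S^3$ has $k$ strictly stable fillings of sectional curvature less than $\varepsilon$ and of pairwise distinct Weyl energies.*

*Proof.* We take boundary connected sums, as in Mazzeo and Pacard [MP]. Take $k$ copies of the sphere of Theorem 4.2, and choose either filling for each copy. Near a flat boundary point, a filling is the upper half-space metric plus an element of $H^\infty$. Remove half-balls of radius $\rho$ at such points, and glue the copies in a chain along the totally geodesic hemispheres. Cut off the $H^\infty$ terms within hyperbolic distance $2$ of the hemispheres.

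The error tends to zero in $H^{10}$ as $\rho\to0$, so Corollary 3.4 applies. The result is a ball, and its conformal infinity does not depend on the choice of fillings. Its energy tends to the sum of the $k$ energies. Using the first filling $1,2,\dots,k$ times gives $k$ different sums. ∎

## 5. Approximation of the conformal infinity by cone structures

From now on, $g_1,\dots,g_k$ are fillings of one metric $\gamma$, given by Theorem 4.3. We use collar coordinates $(y,z)\in S^3\times(0,z_0)$.

### 5.1 Wedges

Model $\mathbb H^4$ on the form $-\sqrt2x_0^2+x_1^2+\dots+x_4^2$. Call a subspace or an isometry *rational* if it is defined over $\mathbb Q(\sqrt2)$. Rational isometries are dense, and so are rational rotations about a given rational plane.

Let $F$ be a half-hyperplane, bounded by a plane $\tilde\Sigma$ called its *edge*. Let $R$ be the rotation of small angle $\delta>0$ about $\tilde\Sigma$. The sector between $F$ and $RF$ is a *wedge*. Its metric is
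$$g_F+\sinh^2\!d(\cdot,\tilde\Sigma)\,d\theta^2,\qquad 0\le\theta\le\delta.$$
Cutting along $F$ and inserting the wedge creates the cone angle $2\pi+\delta$.

A *wedged space* $H$ is obtained from $\mathbb H^4$ by finitely many insertions. We require the closure of each new half-hyperplane, ideal points included, to miss the faces of all earlier wedges. Each wedge is thus inserted either in the original space, called the *root*, or inside an earlier wedge. We call that piece its *parent*.

We regard each wedge as lying in its own copy of $\mathbb H^4$, between $F$ and $RF$. We call $H$ *rational* if all the half-hyperplanes, edges and rotations are rational.

Choose disjoint neighbourhoods of the closures of the edges in the compactification of $H$. In each, interpolate between the smoothed tube near the edge and the cone metric $g_H$. This gives a smooth metric $g'_H$ with $E(g'_H)\in H^\infty$.

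### 5.2 A norm on the boundary

Using a left-invariant frame of $S^3$, we regard tensors as matrix-valued functions. Let $\operatorname{osc}f(y,z)$ be the $L^2$ mean oscillation of $f$ on the ball $B(y,z)$. For a function $e(y,z)$, put
$$[e]^2=\sup_{y_0,\ 0<z\le r\le1}\Big(\frac rz\Big)^{1/5}\frac1{|B(y_0,r)|}\int_{B(y_0,r)}e(y,z)^2\,dy .$$
Then define $\|f\|_\flat=\|f\|_{L^2}+[\operatorname{osc}f]$. This norm is controlled by the $C^1$ norm, and it controls $\sup\operatorname{osc}f$.

Let $S\subset S^3$ be closed, and let $d_S$ be the distance to $S$. We say that $S$ is *$M$-thin* if, in every ball of radius $r\le1$, the set $\{d_S<s\}$ has relative measure at most $Ms/r$. Compact Lipschitz graphs are thin, and the constants add under unions. On a ball of radius $r$, the mean of $\min(1,z/d_S)^2$ is then at most $CMz/r$.

**Lemma 5.1.**

*(i) Let $S$ be thin and $f$ smooth. There are smooth functions $0\le\chi\le1$, vanishing near $S$, with $|\nabla\chi|\le1/d_S$ and with $\|(1-\chi^2)f\|_\flat$ arbitrarily small.*

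*(ii) Let $S$ be $A\eta^{-3}$-thin. Suppose that $|f|\le A\eta$, and that $|\nabla f|\le A/d_S$ off $S$. Then the essential oscillation of $f$ on $B(y,z)$ is at most $C_A\min(\eta,z/d_S)$, and*
$$[\min(\eta,z/d_S)]^2\le C_A\,\eta .$$
*In particular $\|f\|_\flat\to0$ as $\eta\to0$ with $A$ fixed.*

*Proof.* (i) Let $\tilde d$ be a smooth function comparable to $d_S$ off $S$, with bounded gradient. Put $\chi=p\big(T^{-1}\log(s_0/\tilde d)\big)$. Then
$$\operatorname{osc}\chi^2\le C_ST^{-1}\min(1,z/d_S).$$
For $d_S\ge2z$ this follows from the gradient bound. For $d_S\le2z$ it follows from thinness, which bounds the mean of $\log^2(\tilde d/z)$ on $B(y,z)$.

Now $\operatorname{osc}((1-\chi^2)f)$ is bounded both by $C(\operatorname{osc}\chi^2+z)$ and by $Cz^{-3/2}\|(1-\chi^2)f\|_{L^2}$. Use the first bound for $z\le z_*$ and the second for $z\ge z_*$. Take $z_*$ small, then $s_0$ small and $T$ large.

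(ii) The oscillation bound is immediate. The mean of $\min(\eta,z/d_S)^2$ on a ball of radius $r$ is at most
$$C_A\min(\eta^2,\eta^{-3}z/r)\le C_A\,\eta\,(z/r)^{1/5}.\qquad∎$$

### 5.3 Stacks of wedges

Fix a round metric $c_0<\gamma$.

**Proposition 5.2.** *For every $\epsilon>0$ there exist:*

- *a rational wedged space $H$ with wedge angles less than $\epsilon$;*
- *a homeomorphism $\Psi:\mathbb B\to H$;*
- *a measurable metric $\mu$ on $S^3$, with $c_0/2\le\mu\le2\gamma$ and $\|\mu-\gamma\|_\flat<\epsilon$;*
- *a finite sum $\Omega$ of functions $A\min(\eta,z/d_S)$, with $[\Omega]+\sup\Omega<\epsilon$.*

*They have the following two properties.*

1. *For small $z$, and for a constant $C_\mu$ depending on the construction, the following are at most $\Omega+C_\mu z$: the difference $|\Psi^*g_H-z^{-2}(dz^2+\mu)|$; the essential oscillation of $\mu$ on $B(y,z)$; and, for each wedge, the quantity $\delta e^{-3d}$, where $d$ is the distance to its edge.*
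2. *The map $\Psi$ is locally $(1+\epsilon)$-bilipschitz for some continuous metric on $\mathbb B$.*

*Proof.* Taking a matrix square root, write $\gamma-c_0=\alpha_1^2+\alpha_2^2+\alpha_3^2$ with smooth 1-forms $\alpha_i$. Start with $H=\mathbb H^4$ and $\mu=c_0$, where $\Psi$ is given by the geodesic collar of $c_0$. We add the three squares in turn, each with an arbitrarily small error.

We also keep track of a thin set $S$, which contains the ideal boundaries of all wedge faces. Off $S$, the map $\Psi$ will be smooth up to the boundary. Near a point outside $S$, upper half-space coordinates of $H$ then give flat coordinates $y$ in which $\mu=e^{2f}|dy|^2$. In these coordinates,
$$\Psi(y,z)=(y,e^{-f}z)+O(z^2).\tag{5.1}$$

Let $\alpha^2$ be the next square to add.

*Step 1: reduction to one direction.* By Lemma 5.1(i), we may cut off $\alpha$ near $S$. Cover its support by finitely many flat coordinate balls, and cut it off near their boundaries too. Each remaining part lies in a single chart.

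Divide the charts into cubes of small side. Cut off $\alpha$ near their faces by a function $\chi$, and replace it in each cube by its value $\alpha_0$ at the centre. By the two parts of Lemma 5.1, these changes to $\alpha^2$ are small in $\|\cdot\|_\flat$.

In each cube, rotate the coordinates $y=(x,t)\in\mathbb R^2\times\mathbb R$ so that $\alpha_0$ is a multiple of $dt$. The metric to be approximated is now
$$\mu+\chi^2\alpha_0^2=e^{2f}\big(|dx|^2+(1+\sigma)^2dt^2\big),$$
where $\sigma\ge0$ is smooth and compactly supported in the cube. We treat the cubes independently.

*Step 2: the continuous stack.* Work in half-space coordinates, and write $w=(x,z)$. For $r>0$ and $c\in\mathbb R^2$, let
$$\psi_c(w)=\frac{\max(r^2-|w-(c,0)|^2,\,0)}{2r}.$$
Put
$$n(c,t)=\frac{\sigma(c,t)}{\int\psi_0(x,0)\,dx},\qquad\tilde\sigma(w,t)=\int n(c,t)\psi_c(w)\,dc,\qquad\bar I_t=\int_{-\infty}^t\tilde\sigma .$$
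On the boundary, $\tilde\sigma$ is a mollification of $\sigma$, so it converges smoothly to $\sigma$ as $r\to0$. Fix $r$ small and replace $\sigma$ by it.

*Step 3: the discrete stack.* Divide the $(c,t)$-space into cells of side $\eta$. In each cell on which $n$ has positive integral, choose a point $(c_j,t_j)$, with all the $t_j$ distinct. Choose $\delta_j>0$ within $\eta^4$ of that integral. There are $O(\eta^{-3})$ such points, and $\delta_j=O(\eta^3)$.

Insert a wedge of angle $\delta_j$ along
$$F_j=\{t=t_j,\ |w-(c_j,0)|\le r\}.$$
On $F_j$, the function $\psi_{c_j}/z$ is the hyperbolic sine of the distance to the edge. So the wedge has metric $z^{-2}(|dw|^2+\psi_{c_j}^2d\theta^2)$.

Let $I_t=\sum_{t_j<t}\delta_j\psi_{c_j}$. Uniformly in $t$, comparison of Riemann sums with integrals gives
$$|I_t-\bar I_t|+|d_wI_t-d_w\bar I_t|=O(\eta).\tag{5.2}$$
For the derivative, note that the cells in which $d\psi_c(w)$ jumps have total mass $O(\eta)$.

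On the new space, define a coordinate $\tau$ by $\tau=t+I_t$ outside the wedges, and $\tau=t_j+I_{t_j}+\theta\psi_{c_j}$ in the $j$-th wedge. The metric becomes
$$z^{-2}\big(|dw|^2+(d\tau-v)^2\big),$$
where $v=d_wI_t$ outside the wedges and $v=d_wI_{t_j}+\theta\,d\psi_{c_j}$ inside.

Choose a cutoff $\zeta$, even in $z$ and independent of $\eta$, with small support over the cube. It is to equal $1$ near all the half-hyperplanes associated with $\operatorname{supp}n$. Map the old space to the new one by
$$\Theta(w,t)=(w,\tau),\qquad\tau=t+\bar I_t+(1-\zeta)(I_t-\bar I_t).$$
Where $\zeta\ne1$, both $I_t$ and $\bar I_t$ are locally independent of $t$. Thus $\tau$ is Lipschitz and strictly increasing in $t$, and $\Theta$ is a homeomorphism. It is the natural inclusion where $\zeta=0$.

The point $\Theta(w,t)$ has old level $t+O(\eta)$. So (5.2) gives $\Theta^*v=d_w\bar I_t+O(\eta)$, and hence
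$$\Theta^*(d\tau-v)=(1+\tilde\sigma)\,dt+O(\eta).\tag{5.3}$$

Replace $\Psi$ by $\Theta\circ\Psi$, and $\mu$ by the boundary value of $e^{2f}\big(|dx|^2+\Theta^*(d\tau-v)^2\big)$.

Let $S'$ consist of the circular cylinders $|x-c_j|=r$, intersected with the support of $\zeta$, and of the preimages of the ideal wedge faces. It is a union of $O(\eta^{-3})$ uniformly Lipschitz graphs, so it is $O(\eta^{-3})$-thin. Off $S'$, the derivatives of $v$ are bounded outside the wedges. Inside the $j$-th wedge they are $O(1/\psi_{c_j})=O(1/d_{S'})$.

The error in (5.3) therefore satisfies Lemma 5.1(ii), with $A$ independent of $\eta$. The new $\mu$ approximates the required metric in $\|\cdot\|_\flat$ as $\eta\to0$.

At height $z$, the singular loci move by $O(z^2)$, and the $dz$-component of the form (5.3) is $O(z)$. Together with (5.1), this gives property 1 after adding a term $A\min(\eta,z/d_{S'})$ to $\Omega$. For the last quantity in property 1, use $\delta_j=O(\eta^3)$ and $e^{-d}\le Cz/d_{S'}$. Property 2 follows from (5.3). Add $S'$ to $S$.

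*Step 4: rationality.* The closures of the $F_j$ are disjoint. So there is a diffeomorphism of the closed half-space, arbitrarily $C^2$-close to the identity, which is an isometry near each $F_j$ and takes it to a rational half-hyperplane. We choose it compatible with the reflection $z\mapsto-z$ and supported near the $F_j$. It extends isometrically over the wedges, and composing with it preserves the estimates above. We then choose the $\delta_j$ to be angles of rational rotations.

At each stage, up to a uniformly small error, we have added to $\mu$ a nonnegative tensor not exceeding $\alpha^2$. This gives $c_0/2\le\mu\le2\gamma$. ∎

### 5.4 Einstein metrics with a wedged infinity

**Proposition 5.3.** *There are rational wedged spaces $H_j$ with wedge angles tending to zero, identifications $\mathbb B\cong H_j$ by diffeomorphisms, and strictly stable Einstein metrics $g_{i,j}$ on $\mathbb B$ for $1\le i\le k$, such that:*

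*(a) $g_{i,j}\to g_i$ on compact sets, and the curvatures of $g_{i,j}$ are uniformly within $o(1)$ of those of $g_i$;*

*(b) $g_{i,j}-g'_{H_j}\in H^\infty$;*

*(c) for small $\rho$, with $C$ independent of $\rho$,*
$$\limsup_j\|g_{i,j}-g_{i',j}\|_{H^2(z<\rho)}\le C\|g_i-g_{i'}\|_{H^2(z<3\rho)} .$$

*Proof.* Apply Proposition 5.2 with $\epsilon\to0$. We drop the index $j$.

*The background metric.* Let $\mu_z$ be the convolution of $\mu$ at scale $z$, and put $g_\mu=z^{-2}(dz^2+\mu_z)$. The scaled derivatives $(z\partial)^l\mu_z$, for $l\ge1$, are $O(\operatorname{osc}(\mu-\gamma)+z)$. The same bound controls the deviation of the curvature from $-1$, its derivatives, and the errors in Lemma 3.2 for $B=-\log z$. The constants depend only on $c_0$ and $\gamma$.

Put $e=\Omega+C_\mu z$. For small $z$, the map $\Psi$ is locally $(1+Ce)$-bilipschitz from $g_\mu$ to $g'_H$. On balls of fixed radius, both metrics are $Ce$-close to the hyperbolic metric, with any fixed number of derivatives. A $(1+Ce)$-bilipschitz map of hyperbolic balls is $Ce$-close to an isometry, as one sees from the distances to the vertices of a fixed simplex.

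Mollify $\Psi$ at unit scale by centres of mass [Ka]. The resulting map is $Ce$-close to these isometries, with derivatives. Therefore
$$\Psi^*g_H'-g_\mu=O(e)\tag{5.4}$$
for small $z$, with any fixed number of derivatives. On the remaining compact set, property 2 allows us to mollify at a smaller scale. We obtain a local diffeomorphism properly homotopic to a homeomorphism, hence a diffeomorphism. We still call it $\Psi$.

Let $z_1\to0$ so slowly that $g_\mu-z^{-2}(dz^2+\gamma)\to0$ on the shell $z_1\le z\le2z_1$, in all the norms used below. This is possible because $\|\mu-\gamma\|_{L^2}\to0$. Then choose $z_2\ll z_1$ with $C_\mu z_2\to0$, and small enough for (5.4). Define
$$G_i=\begin{cases}g_i& z\ge2z_1,\\ g_\mu& 2z_2\le z\le z_1,\\ \Psi^*g'_H& z\le z_2,\end{cases}$$
with the same interpolating cutoffs for all $i$. These metrics have uniformly bounded geometry, and $E(G_i)\in H^\infty$.

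*The weights.* Since $1.45^2<\frac94$, Lemmas 3.2 and 3.3 give a compact set $K$ and $c>0$ such that
$$Q(h)\ge c\|h\|^2+1.45^2\int_{\mathbb B\setminus K}|h|^2 .$$
Let $d^*$ be the distance obtained by collapsing $K$ to a point, and take
$$\mathcal W=\{e^{-1.45\,d^*(x,\cdot)}\}_{x\in\mathbb B}.$$
Conditions (a) and (b) of Lemma 3.1 hold uniformly.

After enlarging $K$, we have $G_i\ge0.99\,z^{-2}(dz^2+c_0/2)$ outside it. Let $x=(y_*,z_*)$, with $z_*\approx1$ if $x\in K$, and put $\varrho^2=d(y,y_*)^2+z^2+z_*^2$. The formula for hyperbolic distance gives
$$w^2\le C(zz_*/\varrho^2)^{2.85}.$$
For any function $e'$ on the collar, the region $\varrho\approx r$ therefore contributes to $\int w^2e'^2$ at most
$$C[e']^2\Big(\frac{z_*}r\Big)^{2.85}\int_0^r\Big(\frac zr\Big)^{2.85+0.2-3}\frac{dz}z .$$
Summing over dyadic $r\ge z_*$, we get $\int w^2e'^2\le C[e']^2$.

The error $E(G_i)$ and its derivatives are bounded by the sum of:

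- a constant times $\operatorname{osc}(\mu-\gamma)+\Omega$;
- $Cz$ on $z\le2z_1$, and $CC_\mu z$ on $z\le2z_2$;
- terms on the shell $z\approx z_1$ which tend to zero in $L^2$.

Hence $\|E(G_i)\|_{10,\mathcal W}\to0$. Lemma 3.1 gives $g_{i,j}=G_i+h_i$, and proves (a) and (b).

*Proof of (c).* Let $\chi$ be a cutoff equal to $1$ for $z\le\rho$ and to $0$ for $z\ge2\rho$. Put $f=\chi(h_i-h_{i'})$. On the support of $\chi$, the tensor $G_i-G_{i'}$ is a cutoff of $g_i-g_{i'}$. Subtract the two equations (2.3). Since $h_i,h_{i'}\to0$ uniformly with their derivatives,
$$\|P_{G_i}f\|\le C\|g_i-g_{i'}\|_{H^2(z<3\rho)}+o(1)\|f\|_{H^2}+o(1).$$
The last term comes from the fixed compact support of $\nabla\chi$. By Lemma 3.2 and the elliptic estimate, $\|f\|_{H^2}\le C\|P_{G_i}f\|$. This proves (c). ∎

## 6. Construction of the closed manifolds

Let $\Gamma$ be a torsion-free congruence subgroup of the orientation-preserving integral isometries of our quadratic form. The manifold $M_0=\Gamma\backslash\mathbb H^4$ is closed. Rational isometries commensurate $\Gamma$. For a rational subspace, the elements of $\Gamma$ which fix its normal vectors form a cocompact arithmetic lattice of simplest type in that subspace.

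Convex cocompact subgroups of such lattices are separable [BHW, Corollary 1.12]. By Scott's criterion [Sc], this gives:

**(S)** *Every compact subset of a convex cocompact cover of one of these closed arithmetic manifolds embeds in a finite intermediate cover.*

We also use an elementary operation, which we call *extending an end*. Let $\mathcal E$ be an end of a totally geodesic submanifold of codimension $d$ in a convex cocompact cover of $M_0$. Suppose that its normal holonomy is trivial and that its ideal boundary is embedded. If $\mathcal E$ is taken far enough out, the union $\mathcal E\times\mathbb R^d$ of its normal fibres is embedded, and lies in a prescribed neighbourhood of that ideal boundary.

Replace $\mathcal E$ by another hyperbolic continuation $\mathcal E'$, compact or with funnel ends, with holonomy in $\Gamma$ fixing the normal vectors. Replace $\mathcal E\times\mathbb R^d$ by $\mathcal E'\times\mathbb R^d$, with the usual warped metric. The result is complete, maps to $M_0$ by a local isometry, and has a compact conformal compactification. So it is again a convex cocompact cover of $M_0$.

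### 6.1 Closing the edges

Fix one of the spaces $H=H_j$. For each wedge $e$, with edge $\tilde\Sigma_e$, use (S) to choose a closed surface $\Sigma_e=\Lambda_e\backslash\tilde\Sigma_e$ containing a large disc $D$ of the edge. Here $\Lambda_e\subset\Gamma$ fixes the normal vectors of $\tilde\Sigma_e$.

For $D$ large, $g'_H$ is exactly the smoothed tube on $(\tilde\Sigma_e\setminus D)\times\mathbb R^2$. Replace this region by $(\Sigma_e\setminus D)\times\mathbb R^2$. The same replacement for the cone metric gives a complete cone-manifold $\bar H$, with compact singular locus $\bigsqcup\Sigma_e$.

Cut off $g_{i,j}-g'_H$ in a unit neighbourhood of the replaced regions. By Proposition 5.3(b), the error tends to zero in $H^{10}$ as the discs grow. Corollary 3.4 gives strictly stable Einstein metrics $\bar g_i$ on $\bar H$. Outside a compact set, each differs from the cone metric by an element of $H^\infty$. We now fix the surfaces $\Sigma_e$.

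### 6.2 Closing the cone-manifold

**Proposition 6.1.** *Let $K\subset\bar H$ be compact and $\rho_0>0$. There is a closed hyperbolic cone-manifold $Z$ containing $K$ isometrically, with the following properties.*

- *Its singular locus consists of the $\Sigma_e$ and of at most three further copies of each $\Sigma_e$, of cone angles $2\pi\pm\delta_e$.*
- *The further copies have embedded tubes of radius $\rho_0$, disjoint from each other and from $K$.*
- *After smoothing the tubes, its injectivity radius has a lower bound independent of $K$ and $\rho_0$.*

*Proof.* We may take $\rho_0$ large compared with $K$. All ends below are extended beyond distance $\rho_0$, and outside $K$.

*The walls.* Fix a wedge $e$, with rotation $R$. Let $\Pi$ be the hyperplane containing its half-hyperplane. Let $r$ be the reflection in the hyperplane orthogonal to $\Pi$ along $\tilde\Sigma_e$.

Let $\Gamma_e$ consist of the elements of $\Gamma$ which fix the normal vector of $\Pi$ and whose conjugates by $R$ and $r$ lie in $\Gamma$. It is a cocompact lattice in $\Pi$. It contains $\Lambda_e$, because $\Lambda_e$ commutes with $R$ and $r$.

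By (S), some finite cover of $\Gamma_e\backslash\Pi$ contains $\Sigma_e$ with a collar of width $2\rho_0$. Cut it along $\Sigma_e$, and let $F_e$ be the component on the side of the half-hyperplane. Its boundary is $\Sigma_e\sqcup D_e$, where $D_e$ is empty or a second copy of $\Sigma_e$. If $D_e$ is empty, omit the doublings below.

Let $\hat F_e$ be the double of $F_e$ along $D_e$. Its boundary is $\Sigma_e\sqcup\Sigma_e^*$. Its holonomy lies in $\Gamma$. Indeed, the reflections in the lifts of $D_e$ are $\Gamma_e$-conjugates of $r$, and $r\Gamma_er\subset\Gamma$.

*The root.* In the copy of $\mathbb H^4$ containing the root, close the edges of its children as in 6.1. The half-hyperplane of a child $e$ becomes $\Sigma_e\times[0,\infty)$. Extend its end so that it becomes $\hat F_e$, followed by a funnel on $\Sigma_e^*$. By (S), embed a large compact part of the resulting cover in a closed manifold. This manifold contains disjoint walls $\hat F_e$, one for each child.

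*The wedges.* In the copy of $\mathbb H^4$ containing a wedge $e$, close the edge of $e$. Treat its children as we treated those of the root. The two faces of the wedge have become two copies of $\Sigma_e\times[0,\infty)$. Extend them so that they become $F_e$ and $RF_e$, each followed by a funnel on its copy of $D_e$. Both have holonomy in $\Gamma$.

The lines normal to each of these walls along $D_e$ form a rational hypersurface $D_e\times\mathbb R$. Using (S), extend its two ends so that it closes up. We obtain two disjoint closed hypersurfaces, on which $F_e$ and $RF_e$ end orthogonally. Embed a large compact part of the result in a closed manifold $M_e$.

Repeat this construction with the same walls and the same two hypersurfaces, but without making any modification for the children. Call the result $M_e^*$. Cut $M_e$ and $M_e^*$ along the two hypersurfaces, and glue corresponding boundary components.

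The resulting closed hyperbolic manifold contains two copies of $\hat F_e$. They meet at the angle $\delta_e$ along both $\Sigma_e$ and $\Sigma_e^*$. By the mirror symmetry of the walls, the small angle is on the same side at both surfaces. Call that side *inner*, and the other side *outer*. The manifold also contains the walls of the children of $e$, disjoint from these two copies.

*Gluing.* Cut all these manifolds along their walls. For each $e$, glue the two sides of the slit $\hat F_e$ in the parent to the two inner faces. Glue the two outer faces to each other.

The first gluing creates the angle $2\pi+\delta_e$ along $\Sigma_e$ and $\Sigma_e^*$. The second creates two surfaces of angle $2\pi-\delta_e$. Over $K$, the first gluing is the one which defines $\bar H$, so $K$ embeds.

The children of $e$ lie in the inner sector at $\Sigma_e$, and are absent from $M_e^*$. Hence the three additional surfaces have the required tubes, provided that the compact sets in (S) were large enough. With this choice, every unit ball of $Z$ is isometric to a ball in $\bar H$, in one of the model tubes, or in a cover of $M_0$. This gives the bound on the injectivity radius. ∎

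### 6.3 Proof of the main theorem

**Theorem 6.2.** *For every $k\ge2$ and $\varepsilon>0$, there is a closed connected 4-manifold carrying a metric with sectional curvature in $[-1-\varepsilon,-1]$, a hyperbolic cone metric with smooth singular locus and angles within $\varepsilon$ of $2\pi$, and $k$ strictly stable Einstein metrics with sectional curvature less than $\varepsilon$ and pairwise distinct volumes.*

*Proof.* We choose, in this order, a small height $\rho$ in the collar, the index $j$, the surfaces $\Sigma_e$, and finally $K$ and $\rho_0$. Take $K$ connected, and let $N$ be the component of $Z$ containing it. Its cone angles are as close to $2\pi$ as we wish.

*The Einstein metrics.* On $N$, interpolate between $\bar g_i$ and the cone metric near the boundary of $K$. Insert the smoothed tube along each additional singular surface, and cut it off at radius $\rho_0$.

The first error tends to zero in $H^{10}$ as $K$ exhausts $\bar H$. The second has size $O(e^{-3\rho_0})$ on a set of volume $O(e^{3\rho_0})$, because the number and the areas of these surfaces are bounded. So it also tends to zero in $H^{10}$. Corollary 3.4 gives strictly stable Einstein metrics $\hat g_1,\dots,\hat g_k$ on $N$.

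The compact ball $\{z\ge\rho/2\}\subset\mathbb B$, by which we mean the complement of $\{z<\rho/2\}$, is a subset of $N$. On it, $\hat g_i$ is as close to $g_i$ as we wish. Outside it, the curvature of $\hat g_i$ is as close to $-1$ as we wish. In particular the sectional curvature of $\hat g_i$ is less than $\varepsilon$.

*The pinched metric.* We use the warping trick of Farrell and Jones [FJ]. On $\mathbb B$, consider $dr^2+\sinh^2\!r\,\gamma_r$. Here $\gamma_r$ is the unit round metric up to a large radius, and then changes slowly to $\gamma$. Its curvature is arbitrarily close to $-1$. With $z=2e^{-r}$, it equals $z^{-2}(dz^2+\gamma)+O(z)$ near infinity.

Choose this metric before $\rho$. For small $\rho$, it is $C^2$-close to $\hat g_1$ on the shell $\rho\le z\le2\rho$. Use it inside the shell, use $\hat g_1$ outside, and interpolate. After rescaling, the resulting metric on $N$ has curvature in $[-1-\varepsilon,-1]$.

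*The volumes.* Let
$$\mathcal S(g)=\int(\mathrm{scal}_g+6)\,d\mathrm{vol}_g .$$
Our Einstein metrics are critical points of $\mathcal S$, and $\mathcal S(\hat g_i)=-6\operatorname{vol}(\hat g_i)$.

Fix $i\ne i'$. Let $\chi=1$ on $z\ge\rho$ and $\chi=0$ outside $z\ge\rho/2$, and put $\tilde g=\chi\hat g_i+(1-\chi)\hat g_{i'}$.

The modifications of Section 6 used the same cutoffs for all $i$, and their corrections are arbitrarily small in $H^2$. Proposition 5.3(c) therefore gives
$$\|\tilde g-\hat g_i\|_{H^2}\le C\|g_i-g_{i'}\|_{H^2(z<3\rho)}+o(1).$$
This is small when $\rho$ is small, because $g_i-g_{i'}\in H^\infty$. The difference is also uniformly small. Since $\hat g_i$ is critical and has uniformly bounded curvature,
$$|\mathcal S(\tilde g)-\mathcal S(\hat g_i)|\le C\|\tilde g-\hat g_i\|_{H^2}^2 .$$

On the other hand, $\mathcal S(\tilde g)-\mathcal S(\hat g_{i'})$ is an integral over the fixed compact set $z\ge\rho/2$. It is thus arbitrarily close to the corresponding integral $J_\rho$ for the metrics $\chi g_i+(1-\chi)g_{i'}$ and $g_{i'}$ on $\mathbb B$.

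With the usual normalization of $|W|$, the Gauss–Bonnet integrand is
$$|W|^2-\tfrac12|\mathrm{ric}^\circ|^2+\tfrac1{24}(\mathrm{scal}+12)^2-(\mathrm{scal}+6).$$
Its integral does not change under a compactly supported change of metric. The two middle terms vanish outside the interpolation shell, and their integrals are $O(\|g_i-g_{i'}\|^2_{H^2(z<\rho)})$. Hence
$$\lim_{\rho\to0}J_\rho=\int_{\mathbb B}|W(g_i)|^2-\int_{\mathbb B}|W(g_{i'})|^2 .$$

So $\operatorname{vol}(\hat g_i)-\operatorname{vol}(\hat g_{i'})$ is as close as we wish to $-\frac16$ times this difference of energies. That difference is nonzero by Theorem 4.3, and the $k$ volumes are distinct. ∎

&nbsp;

Two questions remain beyond this construction. First, our cone angles are close to $2\pi$, not multiples of it, so $N$ is not exhibited as a Gromov–Thurston branched cover. Theorem 6.2 therefore does not decide the conjecture of [Ha]. It does show that a proof of that conjecture must use more than pinched negative curvature or the existence of a hyperbolic cone metric.

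Second, Lemma 4.1 is special to dimension 4, where the metrics (2.1) with $-1\le\kappa\le0$ and period $2\pi$ are nonpositively curved. In higher dimensions they acquire positive curvature, and their stability would have to be proved by another argument. We also leave open the uniqueness of the Einstein metric on a closed hyperbolic manifold of dimension at least 5.
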